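\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Xb}{\mathbf X}
\newcommand{\Ci}{\mathcal C}
\newcommand{\Fi}{\mathcal F}
\newcommand{\Gi}{\mathcal G}
\newcommand{\Hi}{\mathcal H}
\newcommand{\Si}{\mathcal S}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\lc}{\lambda_{\rm c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sig}{\sigma}
\newcommand{\di}{\mathrm d}

\begin{document}

\title{The incipient infinite cluster of oriented percolation and the contact process in all dimensions}
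\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
The incipient infinite cluster is the critical cluster of the origin, conditioned to be infinite. Van der Hofstad, den Hollander and Slade constructed it for sufficiently spread-out oriented percolation above $4+1$ dimensions, using the lace expansion. We construct it for oriented percolation in every dimension and for the contact process on every countable group on which it has a phase transition. Conditioning on long survival, approaching the critical point from either side, and conditioning on any rare monotone property all lead to the same law. For the usual models on $\Z^d$, so do size-biasing at a late time and conditioning on reaching a distant set. The law is the Doob transform by the harmonic function that comes from an eigenmeasure of the dual process. We prove that this function is unique, which also settles the critical case of a uniqueness problem for eigenmeasures posed by Swart.
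\end{abstract}

\tableofcontents

\section{Introduction}

The contact process and oriented percolation describe an infection that spreads on a grid, in continuous and discrete time respectively. Write $X_t$ for the set of sites that are infected at time $t$ when initially only the origin is. On $\Z^d$, the critical process dies out \cite{BG90}, although its expected lifetime is infinite. The \emph{incipient infinite cluster} is meant to be the critical process conditioned on the null event that it lives forever. It has to be defined as a limit, and there are several candidates.

For unoriented planar percolation, Kesten \cite{Kes86} conditioned the cluster to leave a large box, or to be infinite slightly above the critical point. For oriented percolation, van der Hofstad, den Hollander and Slade \cite{HHS02} weighted the critical law with $|X_T|$, or conditioned it on $X_T\neq\emptyset$, and let $T\to\infty$. They proved that both limits exist and agree if $d>4$ and the range of the model is large enough. (The second limit rested on a hypothesis about the survival probability that was verified in \cite{HHS07}, see also \cite{HH13}.) Their restrictions come from the lace expansion, and leave the following question.
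\begin{quote}
\emph{Does the incipient infinite cluster of oriented percolation exist in every dimension, and is it independent of the way it is constructed?}
\end{quote}
A closely related question is Problem~1 of \cite[Section~1.5]{Swa09}. It asks whether a contact process on a group has only one homogeneous eigenmeasure whose eigenvalue is the exponential growth rate, and whether the process converges to it. This is known for subcritical processes \cite{SS14}. To our knowledge, for critical processes in low dimensions both questions have remained open.

In this paper we give a positive answer to the first question (Theorems \ref{T:iic}--\ref{T:target}). At the critical point we also prove the uniqueness asked for in the second, as well as the convergence whenever the process dies out (Theorem~\ref{T:eig}).

Our starting point is the mechanism by which Campailla and Swart \cite{CS26}, building on \cite{Swa09,Swa18}, prove sharpness of the phase transition. At exponential growth rate zero, an eigenmeasure of the dual process yields a harmonic function $h$, and $1-e^{-\eps h}$ becomes subharmonic after a small change of the rates. We keep the rates fixed and use the same transformation to show that the expected lifetime is infinite. We then compare $h$ with a restart procedure. Infinite expected lifetime forces this comparison to be an equality, which identifies $h$ and shows that the various conditionings all converge to the Doob transform by $h$. No information about critical exponents or crossing probabilities is needed.

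\section{Statement of the results}

\subsection{Definition of the models}

Let $\La$ be a countable group with unit element $0$ and let $\Si$ be the set of its finite subsets. We write $iA:=\{ij:j\in A\}$. We fix a kernel $a\colon\La\times\La\to[0,\infty)$ with
\[
a(ki,kj)=a(i,j)\quad(i,j,k\in\La)\qquad\mbox{and}\qquad 0<|a|:=\sum_{j\in\La}a(0,j)<\infty,
\]
and treat two models at once. Each has a time set $\T$, a parameter $0<\la<\la_{\max}$, and a graphical representation $\omega$ with law $\P=\P_\la$.
\begin{itemize}
\item[(C)] \emph{The contact process.} Here $\T=[0,\infty)$, $a(0,0)=0$, and $\la_{\max}=\infty$. The graphical representation consists of independent Poisson processes of arrows from $i$ to $j$, with rate $\la a(i,j)$, and of recovery marks at $i$, with rate one. An open path moves forward in time, may follow arrows, and avoids recovery marks.
\item[(P)] \emph{Oriented percolation.} Here $\La=\Z^d$ with $d\geq1$, $\T=\{0,1,\ldots\}$, and $\la_{\max}=1/\sup a$. The bonds from $(i,t)$ to $(j,t+1)$ are independently open with probability $\la a(i,j)$. An open path follows open bonds. Integrals over time are to be read as sums.
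\end{itemize}
Let $\Xb_{s,t}(A)$ be the set of sites $j$ such that an open path leads from $A\times\{s\}$ to $(j,t)$, where in case~(C) only the arrows and marks in $(s,t]$ count. For $A\in\Si$ we set
\[
X^A_t:=\Xb_{0,t}(A),\qquad\tau^A:=\inf\{t\in\T:X^A_t=\emptyset\},\qquad P_tf(A):=\E\big[f(X^A_t)\big],
\]
and we drop the superscript when $A=\{0\}$. We also set
\[
\theta_t:=\P[\tau>t],\qquad\pi_t:=\E\big[|X_t|\big],\qquad V:=\int_\T|X_t|\,\di t.
\]
The process \emph{survives} if $\P[\tau=\infty]>0$ and \emph{dies out} otherwise. We assume that it survives for some $\la<\la_{\max}$, and let $\lc$ be the infimum of such $\la$. Comparison with a branching process gives $\lc>0$. Sharpness of the phase transition says that $\E_\la[V]<\infty$ for $\la<\lc$; see \cite[Thm~1]{Swa18} for (C) and \cite{AB87} for (P).

Some of our statements assume that the process dies out at $\lc$. This is known for the nearest-neighbour and finite range spread-out models on $\Z^d$, for all $d\geq1$ \cite{BG90,BG94,GH02}, and for irreducible contact processes on nonamenable groups \cite[Cor.~1.3]{Swa09}.

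\subsection{The critical harmonic function}\label{S:harm}

We call $v\colon\Si\to[0,\infty)$ \emph{harmonic} if $P_tv=v$ for all $t\in\T$, \emph{monotone} if $v(A)\leq v(B)$ for $A\subset B$, and \emph{normalised} if $v(\emptyset)=0$ and $v(\{i\})=1$ for all $i\in\La$.

Consider the following procedure. Pick an infected site of $X^A$ and follow its descendants. If they die out while $X^A$ is still alive, pick a new infected site at that moment, and continue. Formally, put $\sig_1:=0$ if $A\neq\emptyset$. If $\sig_k<\infty$, choose $I_k$ uniformly from $X^A_{\sig_k}$, let
\begin{equation}\label{attempt}
Z^k_t:=\Xb_{\sig_k,\sig_k+t}(\{I_k\})\qquad(t\in\T)
\end{equation}
be the \emph{$k$-th attempt}, and let $\tau_k$ be its extinction time. Put $\sig_{k+1}:=\sig_k+\tau_k$ if this time is finite and $X^A$ is nonempty at this time. All $\sig_k$ that are not defined by these rules are infinite. The expected numbers of attempts up to time $T$ and in total are
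\begin{equation}\label{mdef}
m_T(A):=\sum_{k\geq1}\P[\sig_k\leq T]\qquad\mbox{and}\qquad m(A):=\sum_{k\geq1}\P[\sig_k<\infty].
\end{equation}
We call $A\in\Si$ \emph{reachable} if $\P[X^{\{i\}}_t=A]>0$ for some $i\in\La$ and $t\in\T$.

\begin{theorem}[The critical harmonic function]\label{T:harm}
At $\la=\lc$ there exists a normalised monotone harmonic function $h$. Every such function satisfies $h(A)=m(A)$ for all reachable $A$.
\end{theorem}

Let $\Fi_t$ be the $\sig$-field generated by $\omega$ up to time $t$. Since $h(X_t)$ is a nonnegative martingale with mean one, Kolmogorov's extension theorem gives a unique law $\Q$ for $\omega$ such that
\begin{equation}\label{Qdef}
\Q[F]=\E_{\lc}\big[1_F\,h(X_t)\big]\qquad(t\in\T,\ F\in\Fi_t).
\end{equation}
By Theorem~\ref{T:harm}, it does not depend on the choice of $h$. Under $\Q$, the process $X$ never dies and is a Markov chain with transition probabilities $\P_{\lc}[X^A_t=B]\,h(B)/h(A)$.

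\subsection{The incipient infinite cluster}

An event is \emph{local} if for some $t\in\T$ and $\Delta\in\Si$ it is determined by $(X_s)_{s\leq t}$ together with the marks at sites of $\Delta$, and the arrows or bonds leaving sites of $\Delta$, up to time $t$. In case~(P), this includes all events that depend on finitely many bonds. A sequence of laws converges \emph{locally} if the probability of each local event converges. The following theorem is our main result.

\begin{theorem}[The incipient infinite cluster]\label{T:iic}
Each of the following laws converges locally to $\Q$.
\begin{enumerate}
\item $\P_{\lc}[\,\cdot\mid\tau>T]$ as $T\to\infty$.
\item $\P_\la[\,\cdot\mid\tau=\infty]$ as $\la\downarrow\lc$.
\item $F\mapsto\E_\la[1_FV]/\E_\la[V]$ as $\la\uparrow\lc$.
\item $F\mapsto\E_{\lc}\big[1_F|X_T|\big]/\pi_T$ as $T\to\infty$, provided the process dies out at $\lc$.
\end{enumerate}
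\end{theorem}

Parts (i) and (iv) are the two constructions of \cite{HHS02}. Parts (ii) and (iii) are the oriented versions of constructions from \cite{Kes86} and \cite{HJ04}.

The first three parts are instances of a more general fact. A \emph{trajectory} is a right-continuous function $\gamma\colon\T\to\Si$ that stays empty once it is empty. We write $\gamma\preceq\gamma'$ if $\gamma'$ contains a shifted copy of $\gamma$, that is, if there are $i\in\La$ and $s\in\T$ with $i\gamma_t\subset\gamma'_{s+t}$ for all $t\in\T$. A measurable set $E$ of trajectories is a \emph{monotone property} if $\gamma\in E$ and $\gamma\preceq\gamma'$ imply $\gamma'\in E$. We also write $E$ for the event $\{X\in E\}$. Examples are the events that the lifetime, the total mass $V$, the largest population size, or the number of sites ever infected exceeds a given value.

\begin{theorem}[Conditioning on a monotone property]\label{T:mono}
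\leavevmode
\begin{itemize}
\item[\rm(a)] Let $\la_n\to\lc$ and let $E_n$ be monotone properties with $\P_{\la_n}[E_n]>0$. Assume that $\P_{\la_n}[E_n\cap\{\tau\leq T\}]\to0$ for each $T\in\T$. Then $\P_{\la_n}[\,\cdot\mid E_n]$ converges locally to $\Q$.
\item[\rm(b)] If $E$ is a monotone property and $p:=\P_{\lc}[E]\in(0,1)$, then
\[
\sup_{F\in\Fi_t}\big|\P_{\lc}[F\mid E]-\Q[F]\big|\leq2\sqrt p+\frac{12\,t}{\log(1/p)}\qquad(t\in\T).
\]
\end{itemize}
\end{theorem}

The constants in part~(b) depend on neither the group nor the kernel. Theorems \ref{T:harm} and \ref{T:mono} are proved in Section~\ref{S:restart}, and Theorem~\ref{T:iic}~(iv) in Section~\ref{S:ratio}. The other parts of Theorem~\ref{T:iic} can be derived at once.

\begin{proof}[Proof of Theorem~\ref{T:iic} (i)--(iii)]
Parts (i) and (ii) are special cases of Theorem~\ref{T:mono}~(a). For (iii), let $F$ be local and write
\[
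\frac{\E_\la[1_FV]}{\E_\la[V]}=\int_0^\infty\P_\la[F\mid V>z]\,\frac{\P_\la[V>z]}{\E_\la[V]}\,\di z.
\]
For $\la\leq\lc$, Markov's inequality gives $\P_\la[V>z,\ \tau\leq T]\leq z^{-1}\int_{[0,T]}\pi_t(\lc)\,\di t$. Theorem~\ref{T:mono}~(a) therefore shows that $\P_\la[F\mid V>z]\to\Q[F]$ when $\la\uparrow\lc$ and $z\to\infty$ jointly. The weights in the integral have total mass one. They give mass at most $z_0/\E_\la[V]$ to $[0,z_0]$, and this tends to zero by Proposition~\ref{P:crit} below.
\end{proof}

Reaching a given set of sites is not a monotone property, since it is not shift invariant. For symmetric models it nevertheless gives the same limit. The sets $B_n$ below can be complements of boxes, as in Kesten's construction, but also half-spaces or single sites.

\begin{theorem}[Conditioning on a distant target]\label{T:target}
Let $\La=\Z^d$. Assume that $a(0,y)=a(0,-y)$ for all $y$, that $\{y:a(0,y)>0\}$ is finite and generates $\Z^d$, and that the process dies out at $\lc$. Let $B_n\subset\Z^d$ be nonempty sets whose distance from the origin tends to infinity. Then
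\[
\P_{\lc}\big[\,\cdot\bigm|X_t\cap B_n\neq\emptyset\mbox{ for some }t\in\T\big]
\]
converges locally to $\Q$.
\end{theorem}

\subsection{Uniqueness of the eigenmeasure}

The \emph{exponential growth rate} is $r=r(\la):=\lim_{t\to\infty}t^{-1}\log\pi_t$. We recall in Section~\ref{S:prelim} that it exists and that $r(\lc)=0$.

In case~(C), let $\mathcal P_+$ be the space of all nonempty subsets of $\La$, with the product topology. An \emph{eigenmeasure with eigenvalue zero} is a nonzero, locally finite measure $\mu$ on $\mathcal P_+$ such that for each $t\geq0$, the restriction of $\int\mu(\di B)\,\P[\Xb_{0,t}(B)\in\cdot\,]$ to $\mathcal P_+$ equals $\mu$. It is \emph{homogeneous} if it is invariant under the maps $B\mapsto iB$. We say that $i$ \emph{can infect} $j$ if there are $n\geq0$ and $i=i_0,\ldots,i_n=j$ with $a(i_{l-1},i_l)>0$ for all $l$.

\begin{theorem}[Uniqueness of the eigenmeasure]\label{T:eig}
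Consider a contact process with $r=0$, for example a critical one. Assume that for any two sites there is a site that both can infect. Then there is exactly one homogeneous eigenmeasure $\mu$ with eigenvalue zero and $\mu(\{B:0\in B\})=1$. If moreover the process dies out, then
\[
\frac1{\pi_T}\sum_{i\in\La}\P\big[X^{\{i\}}_T\in\cdot\,\big]\Big|_{\mathcal P_+}\longrightarrow\mu\qquad\mbox{vaguely as }T\to\infty.
\]
\end{theorem}

Uniqueness at eigenvalue zero was proved in \cite[Thm~1.5]{Swa09} when the upper invariant law is nontrivial. That assumption fails for the usual critical contact processes on $\Z^d$ and on trees.

\subsection{Discussion and outline}

Section~\ref{S:prelim} adapts the method of \cite{CS26,Swa09,Swa18}. The construction of the eigenfunction and its exponential transformation are taken from those papers. We include proofs because we also need discrete time and an explicit bound on $\theta_t$.

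The main new step is in Section~\ref{S:restart}. Restarting a process from a single site is a classical device in the supercritical regime, see for example \cite{Dur84}. We use it at the critical point, where it gives two inequalities. Monotonicity gives $m\leq h$, and infinite expected lifetime gives $\E[m(X_t)]\geq1=\E[h(X_t)]$. Hence $m=h$. Each attempt is also a fresh chance for a rare monotone property to occur, which bounds the conditioned law from below by $\Q$ in the limit. Since both are probability laws, this suffices.

The notion of a monotone property and the last step of this argument follow He \cite[Thm~2.1]{He15}, who proved the analogue of Theorem~\ref{T:mono}~(a) for a fixed critical Galton--Watson tree; see also \cite{AD14}. In that setting $h(A)=|A|$ and the lower bound comes from the branching property. Here, the restart procedure takes the place of that property.

Section~\ref{S:ratio} treats the constructions that refer to a fixed time or a fixed place. They need a ratio limit theorem, which we obtain by an argument in the spirit of Choquet and Deny \cite{CD60}. For unoriented percolation in high dimensions, results that resemble Theorem~\ref{T:target} have been proved by other methods in \cite{HJ04,HHH14,CCHS25}.

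We do not treat conditioning on a single space-time point, or the uniqueness of eigenmeasures when $r>0$.

\section{Preliminaries}\label{S:prelim}

\subsection{The exponential growth rate}

The maps $\Xb_{s,t}$ are additive: $\Xb_{s,t}(A\cup B)=\Xb_{s,t}(A)\cup\Xb_{s,t}(B)$. Together with translation invariance, this gives $\pi_t\leq\E[|X^A_t|]\leq|A|\pi_t$ for nonempty $A\in\Si$. By the Markov property,
\begin{equation}\label{submult}
\theta_s\pi_t\leq\pi_{s+t}\leq\pi_s\pi_t\qquad(s,t\in\T).
\end{equation}
Also $e^{-ct}\leq\theta_t\leq\pi_t\leq e^{\la|a|t}$ for some $c<\infty$. By Fekete's lemma, the limit $r$ exists, is finite, and
\begin{equation}\label{fekete}
\pi_t\geq e^{rt}\qquad(t\in\T).
\end{equation}

We will use the standard coupling of different parameters. Fix $\bar\la<\la_{\max}$, give each arrow or open bond of the $\bar\la$-process an independent uniform label in $[0,\bar\la]$, and keep those with label at most $\la$. For $A\in\Si$ and $T\in\T$, the $\bar\la$-process started in $A$ visits finitely many sites up to time $T$, and finitely many arrows or open bonds leave these sites up to time $T$. If $\la_n\to\la<\bar\la$, then almost surely the same ones are kept for $\la_n$ as for $\la$ when $n$ is large. By dominated convergence and Fatou's lemma, we obtain the following.

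\begin{lemma}[Continuity in the parameter]\label{L:cont}
The functions $\la\mapsto\pi_t$ and $\la\mapsto\P_\la[F]$, with $F$ local, are continuous. The functions $\la\mapsto m_T(A)$ are lower semicontinuous.
\end{lemma}

\subsection{Eigenfunctions}

A \emph{capacity} is a monotone function $v\colon\Si\to[0,\infty)$ with $v(\emptyset)=0$ and $v(A\cup B)\leq v(A)+v(B)$. A \emph{$q$-thinning} of a set is the random subset that contains each of its points independently with probability $q$. The next lemma is the construction of \cite[Prop.~4.5 and Lemma~4.6]{CS26}, written in terms of functions instead of measures.

\begin{lemma}[Existence of an eigenfunction]\label{L:eigf}
For each $\la$, there is a normalised capacity $h$ with $P_th=e^{rt}h$ $(t\in\T)$ such that for all $A\in\Si$,
\begin{equation}\label{hprop}
{\rm(i)}\ \sum_{i\in A}\big(h(A)-h(A\setminus\{i\})\big)\leq h(A),\qquad{\rm(ii)}\ \E[h(A_q)]\geq q\,h(A),
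\end{equation}
where $A_q$ is a $q$-thinning of $A$ and $q\in[0,1]$.
\end{lemma}

\begin{proof}
For $\alpha>r$, put $\hat\pi_\alpha:=\int_\T e^{-\alpha t}\pi_t\,\di t<\infty$ and
\[
h_\alpha(A):=\frac1{\hat\pi_\alpha}\int_\T e^{-\alpha t}\,\E\big[|X^A_t|\big]\,\di t.
\]
For each $B\subset\La$, the function $A\mapsto1_{\{A\cap B\neq\emptyset\}}$ is a capacity that satisfies (\ref{hprop}). By additivity, $A\mapsto|X^A_t|$ is a sum of such functions. So $h_\alpha$ is a normalised capacity that satisfies (\ref{hprop}), and in particular $h_\alpha(A)\leq|A|$. Along some sequence $\alpha\downarrow r$, the $h_\alpha$ converge pointwise to a function $h$ with the same properties. The Markov property gives
\[
e^{-\alpha t}P_th_\alpha(A)=h_\alpha(A)-\frac1{\hat\pi_\alpha}\int_{[0,t)}e^{-\alpha s}\,\E\big[|X^A_s|\big]\,\di s.
\]
By (\ref{fekete}), $\hat\pi_\alpha\to\infty$ as $\alpha\downarrow r$. Dominated convergence now yields $P_th=e^{rt}h$.
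\end{proof}

\subsection{The expected lifetime}

We set $\ell_T:=\E[\tau\wedge T]=\int_{[0,T)}\theta_t\,\di t$ for $T\in\T$.

\begin{proposition}[Lower bound on the lifetime]\label{P:life}
If $r>0$, then the process survives. If $r=0$, then
\begin{equation}\label{life}
\theta_t\geq\frac1{6(t+1)}\qquad\mbox{and}\qquad\ell_T\geq\tfrac16\log(T+1)\qquad(t,T\in\T).
\end{equation}
\end{proposition}

\begin{proof}
Let $h$ be as in Lemma~\ref{L:eigf} and put $f_\eps:=1-e^{-\eps h}$ for $0<\eps\leq1$. Adding a site to a set increases $h$ by an amount in $[0,1]$. We claim that for all $t\in\T$,
\begin{equation}\label{feps}
\begin{array}{ll}
P_tf_\eps\geq f_\eps&\mbox{if $r>0$ and $\eps$ is small enough,}\\[3pt]
P_tf_\eps\geq e^{-2\eps t}f_\eps\quad&\mbox{if $r=0$.}
\end{array}
\end{equation}
Since $\theta_t\geq P_tf_\eps(\{0\})$ and $f_\eps(\{0\})\geq\eps e^{-\eps}$, the first line implies survival. The second line, with $\eps=1/(2t+2)$, gives $\theta_t\geq1/(2e(t+1))$ and hence (\ref{life}). It remains to prove (\ref{feps}).

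\emph{Case (C).} Let $G$ be the generator and $G(A,B)$ the jump rates. For functions $f$ that are bounded by a polynomial in $|A|$, one has $\frac{\partial}{\partial t}P_tf=P_tGf$; see \cite[Thm~3.2]{CS26} and the formula following it. In particular $Gh=rh$. Only recoveries decrease $h$, so (\ref{hprop})~(i) gives
\[
\sum_{B\neq A}G(A,B)\,|h(B)-h(A)|=Gh(A)+2\sum_{i\in A}\big(h(A)-h(A\setminus\{i\})\big)\leq(r+2)h(A).
\]
Since $1-e^{-\eps z}\geq\eps z-\eps^2|z|$ for $|z|\leq1$, it follows that
\[
Gf_\eps\geq\big(r-\eps(r+2)\big)\,\eps h\,e^{-\eps h}.
\]
If $r>0$, this is nonnegative for small $\eps$. If $r=0$, it is at least $-2\eps f_\eps$, because $ze^{-z}\leq1-e^{-z}$. This proves (\ref{feps}).

\emph{Case (P).} Put $q:=e^{-\eps}$. Let $H$ be a function on $\{0,1\}^n$ that increases by an amount in $[0,1]$ whenever one coordinate is raised. Let $\xi$ and $\xi'$ be vectors of independent Bernoulli variables with parameters $p_j$ and $qp_j$, respectively. Then
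\begin{equation}\label{tensor}
\E\big[e^{-\eps H(\xi)}\big]\leq e^{-\eps\E[H(\xi')]}.
\end{equation}
For $n=1$ this follows from $1-p(1-e^{-\eps z})\leq e^{-\eps qpz}$ $(0\leq z\leq1)$. The general case follows by induction, since averaging $H$ over one coordinate preserves the assumption on its increments.

The events $\{j\in X^A_1\}$ $(j\in\La)$ are independent. We apply (\ref{tensor}) to $h(X^A_1\cap\Delta)$ with $\Delta$ finite, use (\ref{hprop})~(ii), and let $\Delta\uparrow\La$. This gives
\[
P_1f_\eps\geq1-\exp(-\eps qP_1h)=1-\exp(-\eps qe^rh).
\]
If $\eps\leq r$, the right-hand side is at least $f_\eps$. If $r=0$, it is at least $qf_\eps$ by concavity. Iterating, we obtain (\ref{feps}).
\end{proof}

\begin{proposition}[The critical growth rate]\label{P:crit}
One has $r(\lc)=0$, and $\E_\la[V]\to\infty$ as $\la\uparrow\lc$.
\end{proposition}

\begin{proof}
For $\la>\lc$, survival implies $r\geq0$, so $\pi_t\geq1$ by (\ref{fekete}). By Lemma~\ref{L:cont}, also $\pi_t(\lc)\geq1$ for all $t$. This shows that $r(\lc)\geq0$ and, by monotone convergence, that $\E_\la[V]\to\infty$ as $\la\uparrow\lc$.

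Let $0<q<1$. For each $j\in X_t$, select one open path from $(0,0)$ to $(j,t)$. In case~(P), keep each open bond with probability $q$. A selected path stays open with probability $q^t$, so $r(q\la)\geq r(\la)+\log q$. In case~(C), add recovery marks with rate $q^{-1}-1$. This produces the $q\la$-process, run at speed $q^{-1}$, and a selected path stays open with probability $e^{-(q^{-1}-1)t}$. So $r(q\la)\geq qr(\la)-(1-q)$. In both cases, $r(\lc)>0$ would imply $r(q\lc)>0$ for some $q<1$. By Proposition~\ref{P:life}, this contradicts the definition of $\lc$.
\end{proof}

\section{Restarts and the conditioned process}\label{S:restart}

\subsection{Two inequalities}

Fix $\la$ and $A\in\Si$, and recall the attempts from Subsection~\ref{S:harm}. We make the choices of $I_1,I_2,\ldots$ with independent auxiliary random variables, and let $\Gi_t$ be generated by these variables and $\Fi_t$. The $\sig_k$ are stopping times for this filtration. We will use three properties.
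\begin{itemize}
\item[(R1)] On $\{\sig_k<\infty\}$, the site $I_k$ and the attempts $Z^1,\ldots,Z^{k-1}$ are $\Gi_{\sig_k}$-measurable, and the conditional law of $I_k^{-1}Z^k$ given $\Gi_{\sig_k}$ is the law of $X$.
\item[(R2)] Given $\Gi_{\sig_k}$, the expected number of $l\geq k$ with $\sig_l\leq T$ is at most $(T+1)1_{\{\sig_k\leq T\}}$.
\item[(R3)] The intervals $[\sig_k,\sig_k+\tau_k)$ with $\sig_k<\infty$ partition $[0,\tau^A)$, and $Z^k_t\subset X^A_{\sig_k+t}$ for all $t$.
\end{itemize}
Property (R1) follows from the strong Markov property and translation invariance of $\omega$. For (R2), note that $\tau_k\geq1$ in case~(P). In case~(C), $\tau_k$ is at least the waiting time for a recovery mark at $I_k$, and these waiting times are independent standard exponentials. In particular $\sig_k\to\infty$ almost surely. Now (R3) follows from the construction and the monotonicity of the maps $\Xb_{s,t}$.

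By (R3), at most one attempt is alive at any time. So every monotone $v$ with $v(\emptyset)=0$ satisfies
\[
v(X^A_T)\geq\sum_{k\geq1}1_{\{\sig_k\leq T\}}\,v\big(Z^k_{T-\sig_k}\big).
\]
Taking expectations with the help of (R1), we get
\begin{equation}\label{basic}
P_Tv(A)\geq\sum_{k\geq1}\E\big[1_{\{\sig_k\leq T\}}\,P_{T-\sig_k}v(\{I_k\})\big].
\end{equation}

\begin{lemma}[Restart inequalities]\label{L:two}
\leavevmode
\begin{enumerate}
\item If $v$ is monotone and harmonic and $v(\emptyset)=0$, then
\[
v(A)\geq\sum_{k\geq1}\E\big[1_{\{\sig_k<\infty\}}\,v(\{I_k\})\big]\qquad(A\in\Si).
\]
\item For $t,T\in\T$ with $T>0$, one has $\E[m_T(X_t)]\geq1-t/\ell_T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows by letting $T\to\infty$ in (\ref{basic}). For (ii), observe that by (R3),
\[
\tau^A\wedge T\leq\sum_{k\geq1}1_{\{\sig_k\leq T\}}\,(\tau_k\wedge T).
\]
By (R1), this implies $\E[\tau^A\wedge T]\leq m_T(A)\,\ell_T$. The Markov property of $X$ at time $t$ now gives
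\[
\ell_T\leq t+\E\big[(\tau-t)^+\wedge T\big]\leq t+\E[m_T(X_t)]\,\ell_T.\qedhere
\]
\end{proof}

\subsection{Uniqueness of the harmonic function}

\begin{proposition}[Uniqueness at growth rate zero]\label{P:uniq}
Assume $r=0$. Then $\E[m(X_t)]=1$ for all $t\in\T$. Every normalised monotone harmonic function $v$ satisfies $v\geq m$, with equality on all reachable sets.
\end{proposition}

\begin{proof}
Such a function $v$ exists by Lemma~\ref{L:eigf}, and $v\geq m$ by Lemma~\ref{L:two}~(i). By Proposition~\ref{P:life}, $\ell_T\to\infty$. So Lemma~\ref{L:two}~(ii) and the translation invariance of $m$ give
\[
1\leq\E\big[m(X^{\{i\}}_t)\big]\leq\E\big[v(X^{\{i\}}_t)\big]=v(\{i\})=1\qquad(i\in\La,\ t\in\T).
\]
Therefore $m(X^{\{i\}}_t)=v(X^{\{i\}}_t)$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:harm}]
Combine Proposition~\ref{P:crit}, Lemma~\ref{L:eigf}, and Proposition~\ref{P:uniq}.
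\end{proof}

\subsection{Monotone properties}

The next lemma holds for every $\la$.

\begin{lemma}[Lower bound on the conditioned law]\label{L:cond}
Let $E$ be a monotone property with $\P[E]>0$, let $t,T\in\T$, and put $\eta:=(T+1)\,\P[E\cap\{\tau\leq T\}]$. Then
\begin{equation}\label{cond}
\P[F\mid E]\geq(1-\eta)\,\E\big[1_F\,m_T(X_t)\big]\qquad(F\in\Fi_t).
\end{equation}
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{AE}
\P[X^A\in E]\geq(1-\eta)\,m_T(A)\,\P[E]\qquad(A\in\Si).
\end{equation}
Let $W_k$ be the event that $\sig_k<\infty$ and $I_k^{-1}Z^k\in E$. By (R3), $I_k^{-1}Z^k\preceq X^A$, so $W_k$ implies $X^A\in E$. Splitting according to the first $k$ for which $W_k$ occurs and using (R1), we find that
\begin{align*}
\P[X^A\in E]&\geq\P[E]\sum_{k\geq1}\P\big[\sig_k\leq T\mbox{ and no $W_j$ with $j<k$ occurs}\big]\\
&\geq\P[E]\Big(m_T(A)-\sum_{j\geq1}\sum_{k>j}\P\big[W_j\cap\{\sig_k\leq T\}\big]\Big).
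\end{align*}
By (R2) at time $\sig_{j+1}$ and then (R1) at time $\sig_j$,
\[
\sum_{k>j}\P\big[W_j\cap\{\sig_k\leq T\}\big]\leq(T+1)\,\P\big[W_j\cap\{\sig_{j+1}\leq T\}\big]\leq\eta\,\P[\sig_j\leq T].
\]
Summing over $j$ proves (\ref{AE}).

Since $(X_{t+s})_{s\in\T}\preceq X$, the event $E$ occurs whenever $(X_{t+s})_{s\in\T}\in E$. So (\ref{cond}) follows from the Markov property at time $t$ and (\ref{AE}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:mono}]
(a) Let $F\in\Fi_t$ be local and fix $T$. For $E_n$ and $\la_n$, the constant $\eta$ of Lemma~\ref{L:cond} tends to zero. By Lemma~\ref{L:cont} and Fatou's lemma,
\[
\E_\la\big[1_F\,m_T(X_t)\big]=\sum_{A\in\Si}\P_\la\big[F\cap\{X_t=A\}\big]\,m_T(A)
\]
is lower semicontinuous in $\la$. Hence $\liminf_n\P_{\la_n}[F\mid E_n]\geq\E_{\lc}[1_F\,m_T(X_t)]$. Letting $T\to\infty$ and using Theorem~\ref{T:harm}, we obtain
\[
\liminf_{n\to\infty}\P_{\la_n}[F\mid E_n]\geq\Q[F].
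\]
The same holds for the complement of $F$, so the probabilities converge.

(b) Let $\la=\lc$, $T>0$, and $F\in\Fi_t$. Since $m_T\leq h$, Lemmas \ref{L:cond} and \ref{L:two}~(ii) give
\[
\Q[F]-\P[F\mid E]\leq\E\big[h(X_t)-(1-\eta)\,m_T(X_t)\big]\leq t/\ell_T+\eta.
\]
By taking complements, the same bound holds for the absolute value. Choose $T:=\lfloor p^{-1/2}\rfloor$. Then $\eta\leq(T+1)p\leq2\sqrt p$, while $\ell_T\geq\frac1{12}\log(1/p)$ by (\ref{life}).
\end{proof}

\section{Ratio limits}\label{S:ratio}

\subsection{Space-time harmonic capacities}

Fix a time step $b>0$, with $b=1$ in case~(P). Let $\Hi$ be the set of all sequences $u=(u_k)_{k\in\Z}$ of functions $u_k\colon\Si\to[0,\infty)$ such that $u_k=P_bu_{k+1}$ for all $k$. Let $\Ci\subset\Hi$ consist of the sequences in which every $u_k$ is a capacity. Inequalities and products of sequences are understood pointwise.

\begin{lemma}[Minorants of capacities]\label{L:minor}
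Assume that the process dies out. If $u\in\Ci$, $f\in\Hi$, and $f\leq u$, then $f\in\Ci$.
\end{lemma}

\begin{proof}
Let $A\subset\Delta\in\Si$. We first show that
\begin{equation}\label{agree}
\P\big[X^\Delta_t\neq X^A_t\bigm|X^A_t\big]\leq|\Delta|\,\theta_t.
\end{equation}
The pair $(X^A_t,X^\Delta_t\setminus X^A_t)$ is a Markov chain on pairs of disjoint finite sets. Its transitions are caused by marks at, or arrows and bonds leaving, sites that lie in exactly one of the two sets. Its law therefore does not change if sites of the first set use $\omega$, while sites of the second set use an independent copy $\omega'$. In this version, the first set is a function of $\omega$, and the second is contained in the process started in $\Delta$ that is built from $\omega'$. This proves (\ref{agree}).

Write $f_l=F_lu_l$ with $0\leq F_l\leq1$ $(l\in\Z)$. Fix $k$ and $\Delta$, and for $n\geq1$ put
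\[
g_n(A):=\E\big[F_{k+n}(X^\Delta_{nb})\,u_{k+n}(X^A_{nb})\big]\qquad(A\subset\Delta).
\]
The first factor does not depend on $A$. By additivity, $g_n$ is therefore monotone and subadditive on the subsets of $\Delta$, and $g_n(\emptyset)=0$. If we replace $X^\Delta_{nb}$ by $X^A_{nb}$, the expectation becomes $f_k(A)$. So by (\ref{agree}),
\[
|g_n(A)-f_k(A)|\leq\E\big[u_{k+n}(X^A_{nb})\,1_{\{X^\Delta_{nb}\neq X^A_{nb}\}}\big]\leq|\Delta|\,\theta_{nb}\,u_k(A).
\]
This tends to zero as $n\to\infty$. Since $\Delta$ is arbitrary, $f_k$ is a capacity.
\end{proof}

For $y$ in the centre of $\La$ and $l\in\Z$, define
\[
(S_{y,l}u)_k(A):=u_{k+l}(yA).
\]
These operators commute, and by translation invariance they map each of $\Hi$ and $\Ci$ bijectively onto itself. We call a central element $y$ a \emph{step} if $a(0,y)>0$, or if we are in case~(C) and $y=0$. In both models there is at least one step.

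\begin{lemma}[Harnack inequality]\label{L:harnack}
For each step $y$, there is a $c>0$ such that $cS_{y,1}u\leq u$ for all $u\in\Ci$.
\end{lemma}

\begin{proof}
It suffices to find $c>0$ with $P_bv(A)\geq c\,v(yA)$ for all capacities $v$ and all $A\in\Si$. In case~(P), let $O_i$ be the event that the bond from $(i,0)$ to $(yi,1)$ is open. In case~(C), let $O_i$ be the event that during $(0,b]$ there is no recovery mark at $i$ or $yi$ and, if $y\neq0$, there is an arrow from $i$ to $yi$. Since $a(i,yi)=a(0,y)$, these events have a common probability $p>0$. If $i\in A$, then $O_i$ implies $yi\in X^A_b$.

The graph with edges $\{i,yi\}$ (no edges if $y=0$) has degree at most two, so it has a proper colouring with three colours. This splits $A$ into three sets, within each of which the events $O_i$ are independent. By subadditivity, one of them, say $A'$, satisfies $v(yA')\geq v(yA)/3$. The set $X^A_b$ contains a $p$-thinning of $yA'$.

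Fix an integer $n\geq1/p$, and divide the points of $yA'$ independently and uniformly into $n$ classes. Each class is a $(1/n)$-thinning of $yA'$. By subadditivity, the expected value of $v$ on a class is at least $v(yA')/n$. Since $v$ is monotone, we can take $c=1/(3n)$.
\end{proof}

\begin{proposition}[Logarithmic convexity]\label{P:convex}
Assume that the process dies out. Let $y$ be a product of $l\geq1$ steps and let $S:=S_{y,l}$. Then
\[
u^2\leq(S^{-1}u)(Su)\qquad(u\in\Ci).
\]
\end{proposition}

\begin{proof}
Applying Lemma~\ref{L:harnack} $l$ times, we find $c>0$ such that $cSw\leq w$ for all $w\in\Ci$. Then $w-cSw$ lies in $\Hi$ and is bounded by $w$. So by Lemma~\ref{L:minor}, the operator $1-cS$ maps $\Ci$ into itself. Consequently
\[
(1-cS)^j(cS)^nS^{-1}u\geq0\qquad(j,n\geq0).
\]
For fixed $k$ and $A$, this says that the sequence $x_n:=c^n(S^{n-1}u)_k(A)$ $(n\geq0)$ is completely monotone. By Hausdorff's theorem \cite[Section~VII.3]{Fel71}, there is a finite measure $\rho$ on $[0,1]$ with $x_n=\int z^n\rho(\di z)$. The Cauchy--Schwarz inequality gives $x_1^2\leq x_0x_2$, which is the claim.
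\end{proof}

\subsection{Size-biasing and eigenmeasures}

\begin{proposition}[Ratio limit for the expected size]\label{P:ratio}
Assume that $r=0$ and that the process dies out. Then
\begin{equation}\label{ratio}
\lim_{T\to\infty}\pi_{T-s}/\pi_T=1\qquad(s\in\T).
\end{equation}
\end{proposition}

\begin{proof}
It suffices to take $s=b$, where $b>0$ is arbitrary in case~(C) and $b=1$ in case~(P). Let $T_n\to\infty$ and put
\[
u^n_k(A):=\E\big[|X^A_{T_n-kb}|\big]/\pi_{T_n}\qquad(k\in\Z,\ kb\leq T_n).
\]
These are translation invariant capacities, and $u^n_k=P_bu^n_{k+1}$ whenever both sides are defined. By (\ref{submult}), $u^n_k(A)\leq M_k|A|$, where $M_k:=1/\theta_{kb}$ for $k\geq0$ and $M_k:=\pi_{|k|b}$ for $k<0$. By (\ref{life}) and the assumption $r=0$,
\begin{equation}\label{subexp}
\log M_k=o(|k|)\qquad\mbox{as }k\to\pm\infty.
\end{equation}
Along a subsequence, $u^n$ converges pointwise to a limit $u$, and $u\in\Ci$ by dominated convergence.

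Put $\phi_k:=u_k(\{0\})$, so that $\phi_0=1$. Since $u$ is translation invariant, Proposition~\ref{P:convex}, applied with a single step, gives $\phi_k^2\leq\phi_{k-1}\phi_{k+1}$ for all $k$. It follows that all $\phi_k$ are positive and that $\log\phi_k$ is convex in $k$. Hence $\phi_1^k\leq\phi_k\leq M_k$ for all $k\in\Z$. By (\ref{subexp}), this forces $\phi_1=1$. So $\pi_{T_n-b}/\pi_{T_n}\to1$ along the subsequence. The sequence $T_n$ was arbitrary, so (\ref{ratio}) follows.
\end{proof}

\begin{lemma}[Convergence of the size-biased law]\label{L:bias}
Assume that $r=0$ and that (\ref{ratio}) holds. Then
\begin{equation}\label{bias}
\lim_{T\to\infty}\E\big[1_F|X_T|\big]/\pi_T=\E\big[1_F\,m(X_t)\big]\qquad(t\in\T,\ F\in\Fi_t),
\end{equation}
and $\E[|X^A_T|]/\pi_T\to m(A)$ for each reachable $A$.
\end{lemma}

\begin{proof}
Formula (\ref{basic}) with $v(A)=|A|$ gives
\[
\E\big[|X^A_{T-t}|\big]/\pi_T\geq\sum_{k\geq1}\E\big[1_{\{\sig_k\leq T-t\}}\,\pi_{T-t-\sig_k}/\pi_T\big].
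\]
By (\ref{ratio}) and Fatou's lemma, the lower limit of the left-hand side is at least $m(A)$. The Markov property and a second application of Fatou's lemma yield
\[
\liminf_{T\to\infty}\E\big[1_F|X_T|\big]/\pi_T\geq\E\big[1_F\,m(X_t)\big].
\]
The same holds for the complement of $F$, and $\E[m(X_t)]=1$ by Proposition~\ref{P:uniq}. This proves (\ref{bias}). For the last claim, by translation invariance we may assume that $\P[X_t=A]>0$ for some $t$. Then take $F=\{X_t=A\}$ and use (\ref{ratio}) once more.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:iic} (iv)]
By Propositions \ref{P:crit} and \ref{P:ratio}, Lemma~\ref{L:bias} applies at $\lc$. By Theorem~\ref{T:harm}, the limit in (\ref{bias}) is $\Q[F]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:eig}]
Let $Y$ be the dual contact process, whose kernel is $a^\dagger(i,j):=a(j,i)$. It satisfies $\P[X^B_t\cap A\neq\emptyset]=\P[B\cap Y^A_t\neq\emptyset]$. For a locally finite measure $\nu$ on $\mathcal P_+$, put
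\[
h_\nu(A):=\nu(\{B:A\cap B\neq\emptyset\})\qquad(A\in\Si).
\]
We use the following facts from \cite{CS26}.
\begin{itemize}
\item The quantity $\pi_t$ is the same for $X$ and $Y$ (Lemma~3.11 there).
\item The function $h_\nu$ determines $\nu$, and $\nu_n\to\nu$ vaguely if and only if $h_{\nu_n}\to h_\nu$ pointwise (Lemmas 4.2 and 4.3 there).
\item If $r=0$, then a homogeneous eigenmeasure $\mu$ with eigenvalue zero exists, and for every such $\mu$ the function $h_\mu$ is harmonic for $Y$, with $h_\mu(\{0\})>0$ (Proposition~4.5 and Lemma~4.6 there).
\end{itemize}
In particular, $Y$ has exponential growth rate zero. Let $m^\dagger$ be the function (\ref{mdef}) for $Y$.

Every $A\in\Si$ is reachable for $Y$. Indeed, by our assumption and induction, there is a site $j$ that all sites of $A$ can infect. From $\{j\}$, the chain $Y$ can then get to $A$ in finitely many jumps of positive rate, by first infecting all of $A$ and then letting the other sites recover.

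If $\mu$ is a homogeneous eigenmeasure with eigenvalue zero and $h_\mu(\{0\})=1$, then $h_\mu$ is normalised, monotone, and harmonic for $Y$. Proposition~\ref{P:uniq} gives $h_\mu=m^\dagger$. This proves uniqueness.

If $X$ dies out, then (\ref{ratio}) holds for $X$ by Proposition~\ref{P:ratio}, and hence also for $Y$. Let $\mu_T$ be the measure on the left-hand side of the convergence statement in the theorem. Duality and Lemma~\ref{L:bias}, applied to $Y$, give
\[
h_{\mu_T}(A)=\E\big[|Y^A_T|\big]/\pi_T\longrightarrow m^\dagger(A)=h_\mu(A)\qquad(A\in\Si).
\]
Hence $\mu_T\to\mu$ vaguely.
\end{proof}

\subsection{Distant targets}

\begin{proof}[Proof of Theorem~\ref{T:target}]
We work at $\lc$ and use additive notation. Let $D:=\{y:a(0,y)>0\}$, let $\|x\|$ be the word length of $x$ with respect to $D$, and let $d_n:=\min_{x\in B_n}\|x\|$, so that $d_n\to\infty$. Define capacities
\[
g_n(A):=\P\big[X^A_t\cap B_n\neq\emptyset\mbox{ for some }t\in\T\big]\qquad\mbox{and}\qquad v_n:=g_n/g_n(\{0\}).
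\]
We will show that $v_n\to m$ on reachable sets.

We first prove that limit points of $v_n$ exist and are harmonic. Choose $K\geq1$ such that $\P[y\in X_1]\geq1/K$ for all $y\in D$. Then $g_n(\{x+y\})\leq Kg_n(\{x\})$ for $y\in D$, and hence
\begin{equation}\label{Kbd}
g_n(\{0\})\geq K^{-d_n}\qquad\mbox{and}\qquad v_n(A)\leq\sum_{x\in A}K^{\|x\|}.
\end{equation}
Let $R^A_t:=\bigcup_{s\leq t}X^A_s$. Then
\begin{equation}\label{range}
C_{A,t}:=\E\Big[\sum_{x\in R^A_t}(2K)^{\|x\|}\Big]<\infty.
\end{equation}
In case~(P) this holds because $R^A_t$ lies in a fixed finite set. In case~(C) it holds because the expected number of chains of $l$ successive arrows that start in $A$ and end by time $t$ is $|A|(\lc|a|t)^l/l!$. By the Markov property,
\[
0\leq g_n(A)-P_tg_n(A)\leq\P\big[R^A_t\cap B_n\neq\emptyset\big]\leq C_{A,t}(2K)^{-d_n}.
\]
With (\ref{Kbd}), this shows that $v_n-P_tv_n\to0$ pointwise. By (\ref{Kbd}), every subsequence of $(v_n)$ has a further subsequence that converges pointwise. By (\ref{range}) and dominated convergence, any such limit $v$ is a harmonic capacity, and $v(\{0\})=1$.

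We next prove that $\phi(x):=v(\{x\})$ is constant. Every $z\in\Z^d$ is a sum of steps. So Proposition~\ref{P:convex}, applied to the constant sequence $u_k:=v$, gives
\[
\phi(x)^2\leq\phi(x-z)\,\phi(x+z)\qquad(x,z\in\Z^d).
\]
Let $\kappa_A(z):=\sum_k\P[\sig_k<\infty,\ I_k=z]$ be the expected number of attempts that start at $z$ when the initial state is $A$, and put $\kappa(z):=\E[\kappa_{X_1}(z)]$. Then $\sum_z\kappa(z)=\E[m(X_1)]=1$ by Proposition~\ref{P:uniq}, and $\kappa(y)>0$ for $y\in D$. Since $a$ is symmetric and the sites $I_k$ are chosen uniformly, $\kappa(z)=\kappa(-z)$. Lemma~\ref{L:two}~(i), applied to $v(x+\cdot\,)$, now gives
\begin{align*}
\phi(x)=\E\big[v(x+X_1)\big]&\geq\sum_z\kappa(z)\,\frac{\phi(x+z)+\phi(x-z)}2\\
&\geq\sum_z\kappa(z)\sqrt{\phi(x+z)\,\phi(x-z)}\;\geq\;\phi(x).
\end{align*}
Equality holds throughout, so $\phi(x+y)=\phi(x-y)=\phi(x)$ for all $y\in D$. Hence $\phi\equiv1$.

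Thus $v$ is normalised, and Proposition~\ref{P:uniq} shows that $v=m$ on reachable sets. As this holds for every limit point, $v_n(X_t)\to m(X_t)$ almost surely. For $F\in\Fi_t$, the Markov property and Fatou's lemma give
\[
\liminf_{n\to\infty}\P\big[F\bigm|X_s\cap B_n\neq\emptyset\mbox{ for some }s\big]\geq\liminf_{n\to\infty}\E\big[1_F\,v_n(X_t)\big]\geq\Q[F].
\]
Applying this also to the complement of $F$ completes the proof.
\end{proof}

\end{document}
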